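\documentclass[12pt,a4paper]{article}

\usepackage{amsfonts,amsmath,amssymb}

\title{Frobenius slopes and the Hodge filtration in infinite level \\ (with applications to abelian schemes)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Fil}{\mathop{\rm Fil}\nolimits}
\newcommand{\length}{\mathop{\rm length}\nolimits}
\newcommand{\Inf}{\mathrm{inf}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\spe}{\mathrm{sp}}
\def \Z {\mathbf Z}
\def \F {\mathbf F}

\begin{document}

\maketitle

\begin{abstract}
We prove that Grothendieck's infinitesimal site, together with its Hodge filtration, determines the Betti numbers and the Newton polygons of the rigid cohomology of any proper scheme over a perfect field of characteristic $p$. They appear in an asymptotic formula, with bounded error, for some modules of finite length whose definition involves neither Frobenius nor divided powers. In mixed characteristic, we obtain a logarithmic growth theorem for de Rham classes of any degree, with no assumption on the reduction. For smooth schemes, and in degrees at most $p-2$, we recover crystalline cohomology exactly, with its torsion and its Frobenius. As an application, we compute the closed invariant forms of higher level on any abelian scheme, with their filtration.
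\end{abstract}

\tableofcontents

%
%
\section*{Introduction}

Divided powers entered $p$-adic cohomology because the infinitesimal site of \cite{Gr} gives the wrong Betti numbers in characteristic $p$. A. Ogus determined what is lost in \cite{Og}: the infinitesimal cohomology of a proper smooth variety is only the unit root part of its crystalline cohomology. Between the two theories lie P. Berthelot's crystalline cohomologies of level $m$, the infinitesimal one being the case $m = \infty$. In \cite{LQ04}, B. Le Stum and A. Quir\'os studied their Hodge filtration and proposed to use its torsion as a source of geometric invariants. They showed, for $p = 3$ and $m = 1$, that it detects the supersingular fiber of the Legendre family. One is led to ask how much of Frobenius this filtration knows in general.

\bigskip

We show that it knows all the slopes, in all degrees, whatever the singularities. Let $X$ be a proper scheme over a perfect field $\kappa$, and let $W = W(\kappa)$. Let $\mathcal I$ be the kernel of $\mathcal O \to \mathcal O_X$ on the infinitesimal site of $X/W$, and let $M(l,k)$ be the image of
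$$
H^n((X/W)_{\Inf}, \mathcal O/\mathcal I^l) \longrightarrow H^n((X/W)_{\Inf}, \mathcal O/\mathcal I^k).
$$
If $\lambda_1, \ldots, \lambda_b$ are the slopes of $H^n_{\rig}(X)$, then theorem \ref{main} says that, up to a summand of bounded length,
$$
M(l,k) \simeq \bigoplus_{i=1}^b W/p^{e_i}, \qquad e_i = \max(0,\ k - \lambda_i \log_p l) + O(1),
$$
uniformly for $l \geq Ck^2$. Letting $l$ go to infinity first leaves only the slope $0$, as in the theorem of Ogus. Taking $l = k^3$ gives the Betti number $b$ and the whole Newton polygon. A relative version computes the same invariants for the cohomology with compact support of any variety.

\bigskip

The same method applies to a proper scheme over $W$ with smooth generic fiber. The Hodge filtration then defines a decreasing sequence of lattices $L_l$ in de Rham cohomology. We prove in theorem \ref{growth} that the denominator of a class with respect to $L_l$ grows polynomially in $l$ if the class comes from the rigid cohomology of the special fiber, and at least exponentially if it does not. In the first case, the exponent is the slope of the class.

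For smooth schemes there are also exact results, which take torsion into account. In degrees $n \leq p-2$, the groups $H^n(\mathcal O/\mathcal I^{p^{m+1}})$ over a base killed by $p^{p^m}$ are crystalline cohomology groups, and the projections between them are the Frobenius maps (theorem \ref{exact}).

\bigskip

Section 1 contains a descent statement for \v Cech-Alexander complexes. In section 2, we compare the $\mathcal I$-adic filtration with the tubes of radius $|p|^{1/p^m}$. Frobenius identifies the cohomologies of all these tubes, and this is what makes our estimates uniform in $m$. Section 3 proves the two asymptotic theorems. Section 4 depends only on section 1. It relates the Hodge filtration of level $m$ to the kernels of the powers of Frobenius and proves the exact comparison. In section 5, we compute the invariants of Le Stum and Quir\'os for all abelian schemes.

\bigskip

Several ingredients are known. Frobenius descent is due to Berthelot (\cite{Be00}; see \cite{LQ01} and \cite{Mi} for cohomology). The idea of reaching rigid cohomology by letting the level grow is also his, and is used in \cite{EL} and \cite{Cr}. The proof of proposition \ref{rigid} follows B. Bhatt and A. J. de Jong \cite{BJ}. Lemma \ref{rational} is close to the finiteness theorems of \cite{GK}, and the compactness of Frobenius is an idea of B. Dwork. For solutions of differential equations and for abelian integrals, the link between slopes and denominators goes back to \cite{Dw} and \cite{Ka81}; see also \cite{CT09}. Recent accounts of infinitesimal cohomology in characteristic $p$ are given in \cite{An} and \cite{Gm}. Their comparison theorems, like that of Ogus, concern the limit over $l$, in which the positive slopes have disappeared.

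%
%
\section*{Conventions}

We fix a prime $p$ and a perfect field $\kappa$ of characteristic $p$, and we write $W = W(\kappa)$ and $K = W[1/p]$. If $M$ is a $W$-module of finite length, the integers $e_1(M) \geq e_2(M) \geq \cdots \geq 0$ are defined by $M \simeq \bigoplus W/p^{e_i(M)}$. They do not increase when $M$ is replaced by a subquotient. A hat denotes $p$-adic completion. A cosimplicial abelian group, with cofaces $d^i$ and codegeneracies $s^j$, is seen as a complex with $d = \sum (-1)^i d^i$.

%
%
\section{Generalities about \v Cech-Alexander complexes}

Let $R$ be a ring and $X$ a separated $R$-scheme of finite type.

\subsection{Definition} An \emph{atlas} of $X$ is a finite affine open covering $(U_i)$, together with closed immersions $U_i \hookrightarrow Y_i$ into smooth affine $R$-schemes.

\bigskip

Set $U = \coprod U_i$ and $Y = \coprod Y_i$. The $(q+1)$-fold fiber product $U(q)$ of $U$ over $X$ is closed in $Y^{q+1}$. We denote by $B(q)$ the ring of $Y^{q+1}$ and by $I(q)$ the ideal of $U(q)$. This defines a cosimplicial ring $B$ and a cosimplicial ideal $I$. By the \v Cech-Alexander method (\cite{Gr}, section 5), we have
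$$
H^n_{\Inf}(X,k) := H^n((X/R)_{\Inf}, \mathcal O/\mathcal I^k) = H^n(B/I^k).
$$
Indeed, the infinitesimal neighborhoods of $U$ in $Y$ cover the final object, and $\mathcal O/\mathcal I^k$ is acyclic and eventually constant on those of $U(q)$ in $Y^{q+1}$.

\subsection{Remark} \label{local} The complex $B/I^k$ is the complex of sections of a complex of acyclic Zariski sheaves on $X$. On an affine open subset $V$ of some $U_i$, the latter is homotopy equivalent to the complex defined by any single embedding of $V$ into a smooth affine scheme. This is because formal smoothness provides morphisms in both directions between the completed embeddings, and two morphisms over $V$ induce homotopic simplicial maps. The same applies to the functorial constructions with divided power envelopes of section 4.

\subsection{Lemma} \label{coherent} \emph{If $R$ is noetherian and $X$ is proper, then $H^n_{\Inf}(X,k)$ is a finitely generated $R$-module.}

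\bigskip

{\bf Proof : } The complex of sheaves defined by $I^w/I^{w+1}$ is $\mathcal O_X$-linear, and so are the homotopies of remark \ref{local}. For a single embedding, its terms are coherent. Thus its cohomology sheaves are coherent, and its hypercohomology is finitely generated.

\subsection{Lemma} \label{prism} \emph{Let $M$ be a cosimplicial abelian group. Assume that each $M(q)$ is endowed with endomorphisms $g_0, \ldots, g_{q+1}$ such that
$$
g_j d^i = d^i g_{j-1} \ \mbox{ for } i < j, \qquad g_j d^i = d^i g_j \ \mbox{ for } i \geq j.
$$
Then the endomorphisms of the complex $M$ given in degree $q$ by $g_0$ and by $g_{q+1}$ are homotopic.}

\bigskip

{\bf Proof : } Let $h = \sum_{j=0}^{q-1} (-1)^j s^j g_{j+1}$ on $M(q)$. In $hd = \sum (-1)^{i+j} s^j g_{j+1} d^i$, the terms with $i = j$ and $i = j+1$ add up to $\sum_{j=0}^q (g_j - g_{j+1}) = g_0 - g_{q+1}$. Moreover, $s^j g_{j+1} d^i$ equals $d^i s^{j-1} g_j$ if $i < j$, and $d^{i-1} s^j g_{j+1}$ if $i > j+1$. Hence the other terms add up to $-dh$.

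\subsection{Proposition} \label{descent} \emph{Let $S \to S'$ be a morphism of $R$-algebras that has an $S$-linear retraction $\rho$. Let $M$ be a cosimplicial module over $S^{\otimes (\bullet+1)}$ and let
$$
M'(q) = M(q) \otimes_{S^{\otimes (q+1)}} S'^{\otimes (q+1)}.
$$
Then $M \to M'$ is a homotopy equivalence of complexes of $R$-modules. The inverse and the homotopy are functorial in $M$.}

\bigskip

{\bf Proof : } Since $\rho(1) = 1$, the maps $1 \otimes \rho^{\otimes (q+1)}$ commute with the cofaces. They define a retraction $M' \to M$. Let $g$ be the composite $S' \to S \to S'$. Number the factors of $S'^{\otimes (q+1)}$ from $0$ to $q$, and let $g_j$ be the endomorphism of $M'(q)$ that applies $g$ to the factors of index less than $j$. It is well defined because $g$ is $S$-linear, and lemma \ref{prism} applies because $g(1) = 1$.

%
%
\section{Tubes of higher level and Frobenius}

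In this section and the next one, $R = W$ and $X$ is a proper $W$-scheme with special fiber $X_0$. The case $X = X_0$ is allowed. We fix an integer $n \geq 0$ and an atlas in which all the $Y_i$ are equal to the same affine space $\mathbf A^d_W$. Constants may depend on $X$, on the atlas and on $n$.

Raising the coordinates to the $p$-th power defines a semilinear lifting $\phi$ of Frobenius on $B$. It makes $B(0)$ a free module over itself, with a basis containing $1$.

\subsection{Definition} If $f_1, \ldots, f_N$ generate $I(q)$, the \emph{tube algebra of level $m$} is
$$
T_m(q) = B(q)\big[f_1^{p^m}/p, \ldots, f_N^{p^m}/p\big] \subset B(q)[1/p].
$$
We write $H^q_m = H^q(\widehat T_m)$.

\bigskip

If $J_m$ denotes the ideal generated by $p$ and $\phi^m(I)$, then $T_m = \bigcup_s p^{-s} J_m^s$. Thus the $T_m$ do not depend on the generators, and they form a decreasing sequence of cosimplicial rings without $p$-torsion. Since $\phi$ is flat, $T_{m+1}$ is the base change of $T_m$ by $\phi$. Proposition \ref{descent} therefore gives the following :

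\subsection{Proposition} \label{frob} \emph{The map $\phi : T_m \to T_{m+1}$ is a semilinear homotopy equivalence. The inverse and the homotopy are compatible with the inclusions when $m$ varies.}

\bigskip

We denote by $F$ the endomorphism of $H^q_0$ induced by $\phi : T_0 \to T_1 \subset T_0$. The bijections $\phi^m : H^q_0 \to H^q_m$ identify the restriction map $H^q_{m+a} \to H^q_m$ with $F^a$. The same is true for the complexes $T_m/p^r$.

\subsection{Lemma} \label{compare} \emph{There exist integers $N, e \geq 1$ such that the following holds in cosimplicial degrees at most $n+2$.
\begin{enumerate}
\item For all $r, m \geq 0$, we have $I^r \subset p^r T_0$ and $I^{p^m(r+N)} \subset p^r T_m$.
\item If $p^m \geq k + e$, there is a morphism of $B$-algebras $\theta : T_m \to B/I^k$. It commutes with the cofaces and with changes of $m$ and $k$. Its composite with $B/I^k \to T_0/p^k$ is the natural map.
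\end{enumerate}}

{\bf Proof : } Let $N$ bound the number of generators of $I$ in these degrees. A monomial of degree $p^m(r+N)$ in $f_1, \ldots, f_N$ is divisible by a monomial of degree $r$ in the $f_i^{p^m}$. The first assertion follows.

By the Artin-Rees lemma, there is an $e \geq 1$ such that $I^u \cap pB \subset pI^{u-e}$ for all $u \geq e$. The $B$-module $Q_m = \sum_{s \geq 1} p^{-s} I^{sp^m}$ is stable under multiplication, and $T_m \subset B + Q_m$. We claim that $B \cap Q_m \subset I^k$. Let $b = \sum_{s=1}^t p^{-s} a_s$ be in $B$, with $a_s \in I^{sp^m}$. Then $a_t \in pB$, so that $a_t/p \in I^{tp^m - e}$. If $t > 1$, this element lies in $I^{(t-1)p^m}$ and we may lower $t$. If $t = 1$, we get $b \in I^{p^m - e} \subset I^k$.

We may thus set $\theta(b + x) = b \bmod I^k$ for $b \in B$ and $x \in Q_m$. The compatibilities follow from $Q_{m+1} \subset Q_m \subset p^{p^m - 1} T_0 \subset p^k T_0$.

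\subsection{Notations} We denote by $m(k)$ the smallest integer $m$ such that $p^m \geq k + e$. Note that $m(k) = \log_p k + O(1)$ for $k \geq 1$.

\bigskip

The Banach space $E_m(q) = \widehat T_m(q)[1/p]$, with unit ball $\widehat T_m(q)$, is the ring of the affinoid domain $|f_i| \leq |p|^{1/p^m}$. The union of these domains is the tube $]U_0(q)[$ of the special fiber of $U(q)$, which is quasi-Stein. Its ring $E(q) = \varprojlim E_m(q)$ is a Fr\'echet space for the increasing seminorms $|\ |_m$. It has dense image in each $E_m(q)$, because this is already true of $B(q)[1/p]$.

We use two facts about the rigid cohomology of the proper scheme $X_0$. First, it is the cohomology of the double complex $\Gamma(]U_0(\bullet)[, \Omega^\bullet)$, and its Frobenius $F$ is induced by $\phi$ (\cite{Be86}, \cite{CT03}). Second, it is finite dimensional in each degree (\cite{Be97}, \cite{Ke}).

\subsection{Proposition} \label{rigid} \emph{We have $H^q(E) = H^q_{\rig}(X_0/K)$, and $F$ is bijective on this space.}

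\bigskip

{\bf Proof : } We must see that the complex $\Gamma(]U_0(\bullet)[, \Omega^v)$ is acyclic for $v > 0$. In degree $q$, the module of $1$-forms is free over $E(q)$ on the differentials of the coordinates of the $q+1$ factors of $Y^{q+1}$. Let $g_j$ be the linear map that kills those coming from the factors of index less than $j$ and fixes the others. Lemma \ref{prism}, applied to the maps $\bigwedge^v g_j$, shows that the identity is homotopic to $0$. The last assertion follows from proposition \ref{frob} by passing to the limit.

\subsection{Lemma} \label{rational} \emph{The map $H^q(E) \to H^q_0[1/p]$ is injective, and its image is $F^a H^q_0[1/p]$ for all large $a$.}

\bigskip

{\bf Proof : } Let $Z \subset E(q)$ be the space of cocycles and $s : H^q(E) \to Z$ a linear section. Since $H^q(E)$ and $H^{q+1}(E)$ are finite dimensional, the open mapping theorem has two consequences.
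\begin{itemize}
\item The projection $Z \to H^q(E)$ is continuous for some seminorm $|\ |_{m_0}$.
\item For each $m$ there is a $\mu(m) \geq m$ such that, if $b_i$ are coboundaries of degree $q$ or $q+1$ with $|b_i|_{\mu(m)} \to 0$, then $b_i = dy_i$ with $|y_i|_m \to 0$.
\end{itemize}

If $z \in Z$ becomes a coboundary in $E_{m_0}$, then by density it is a limit, for $|\ |_{m_0}$, of coboundaries of $E$. Its class is therefore $0$. Now if $h \in H^q(E)$ vanishes in $H^q(E_0)$, then $F^{m_0}h$ vanishes in $H^q(E_{m_0})$. Hence $F^{m_0}h = 0$ and $h = 0$.

Let $m_1 = \max(m_0, \mu(0))$ and $a \geq \mu(m_1)$, and let $z$ be a cocycle in $E_a(q)$. Choose $x_i \in E(q)$ converging to $z$ in $E_a(q)$. Since $|dx_i|_a \to 0$, we have $dx_i = dy_i$ with $|y_i|_{m_1} \to 0$. The cocycles $x_i - y_i$ converge to $z$ in $E_{m_1}(q)$. Write $x_i - y_i = s(h_i) + b_i$, where $b_i$ is a coboundary. As $m_1 \geq m_0$, the $h_i$ have a limit $h$, and so $|b_{i+1} - b_i|_{m_1} \to 0$. Thus $b_{i+1} - b_i = dw_i$ with $|w_i|_0 \to 0$, and we obtain
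$$
z = s(h) + b_1 + d\Big(\sum_{i \geq 1} w_i\Big) \quad \mbox{in } E_0(q).
$$
This shows that $F^a H^q_0[1/p] \subset H^q(E)$. The other inclusion holds because $E \to E_0$ factors through $E_a$.

\subsection{Lemma} \label{finite} \emph{For $q \leq n+1$ and large $a$, the $W$-module $F^a H^q_0$ is finitely generated.}

\bigskip

{\bf Proof : } Take $a$ and $s$ as in the previous proof. Consider the Banach space of triples $(z, h, w)$, where $z \in E_a(q)$ is a cocycle, $h \in H^q(E)$, $w \in E_0(q-1)$ and $z = s(h) + dw$ in $E_0(q)$. Its projection to the space of cocycles of $E_a(q)$ is surjective, hence open. Choose a lattice $\Lambda' \subset H^q(E)$ that $s$ maps into $\widehat T_0(q)$. Then there is a $c$ such that any cocycle in $p^c \widehat T_a(q)$ comes from a triple with $h \in \Lambda'$ and $w \in \widehat T_0(q-1)$. It follows that $p^c F^a H^q_0$ is finitely generated.

Let $u = m(1)$. By lemma \ref{compare}, the map $H^q(T_u/p) \to H^q(T_0/p)$ factors through $H^q(B/(I + pB)) = H^q(X_0, \mathcal O_{X_0})$, which is finite dimensional. Since $H^q_0/p$ injects into $H^q(T_0/p)$, we get $F^u H^q_0 \subset M_1 + pH^q_0$ with $M_1$ finitely generated. By iteration, $F^{uc} H^q_0 \subset M_c + p^c H^q_0$ with $M_c$ finitely generated. Hence $F^{a + uc} H^q_0$ is finitely generated.

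\subsection{Notations} \label{lattice} We fix $a$ and $c$ such that, for $q = n$ and $q = n+1$, lemmas \ref{rational} and \ref{finite} hold and $p^c$ kills the torsion of $F^a H^q_0$. Then
$$
\Lambda := p^c F^a H^n_0
$$
is at the same time a submodule of $H^n_0$ and an $F$-stable lattice in $H := H^n_{\rig}(X_0/K)$. We set $\Lambda_m = F^m \Lambda$ and we fix $\nu$ such that $p^\nu \Lambda \subset \Lambda_1$. The maps
$$
\iota_m : \Lambda_m \to H^n_m, \qquad F^m x \mapsto \phi^m(x)
$$
are $W$-linear. They are compatible with the inclusions $\Lambda_{m+1} \subset \Lambda_m$ and the restriction maps.

\subsection{Proposition} \label{uniform} \emph{There exist constants $c_1$ and $g$ such that the following holds for all $m, r \geq 0$.
\begin{enumerate}
\item If $x$ is in the image of $H^n(T_{m+2a}/p^r) \to H^n(T_m/p^r)$, then $p^{2c}x$ is the reduction of $\iota_m(h)$ for some $h \in \Lambda_m$.
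\item This image can be generated by $g$ elements.
\item If $h \in \Lambda_m$ and $\iota_m(h)$ reduces to $0$ in $H^n(T_m/p^r)$, then $h \in p^{r - c_1} \Lambda_m$.
\end{enumerate}}

{\bf Proof : } By proposition \ref{frob}, we may assume that $m = 0$. We use the exact sequences
$$
0 \to H^n_j/p^r \to H^n(T_j/p^r) \to H^{n+1}_j[p^r] \to 0.
$$
Let $G$ be the image of $H^n(T_{2a}/p^r)$ in $H^n(T_a/p^r)$. Its image in $H^{n+1}_a$ lies in the torsion of $\phi^a(F^a H^{n+1}_0)$. It is therefore killed by $p^c$, so that $p^c G$ comes from $H^n_a$. Since $p^c H^n_a$ maps onto $\Lambda$, we get the first assertion. The same argument gives the second one, with $g$ the sum of the numbers of generators of $F^a H^n_0$ and $F^a H^{n+1}_0$.

Finally, if $h \in \Lambda \cap p^r H^n_0$, then $p^c F^a h \in p^r \Lambda \subset p^{r - a\nu} F^a \Lambda$. We may thus take $c_1 = c + a\nu$.

%
%
\section{Slopes and the Hodge filtration}

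The terms of $B/I^k$ have bounded $p$-torsion, and its cohomology is finitely generated by lemma \ref{coherent}. So $p$-adic completion does not change this cohomology, and $\theta \circ \iota_{m(k)}$ defines a linear map
$$
\pi_k : \Lambda_{m(k)} \longrightarrow H^n_{\Inf}(X,k).
$$
These maps are compatible when $k$ varies. We first show that they account for all the classes that lift far enough.

\subsection{Proposition} \label{image} \emph{There exist constants $C \geq 1$ and $c_2$ with the following property. Let $k, r \geq 1$, let $l \geq Ckr$ and let $x \in H^n_{\Inf}(X,l)$. Then there is an $h \in \Lambda_{m(l)}$ such that $p^{c_2}x$ and $\pi_k(h)$ have the same image in $H^n(B/(I^k + p^r B))$.}

\bigskip

{\bf Proof : } We look at $x$ in all levels at once: the higher the level, the lower the precision. Set $r_j = \lfloor l/p^{j+2a} \rfloor - N$. With $C = p^{2a+1}(1+e)(1+N)$, we have $r_{m(k)} \geq r$. Let $J$ be the largest integer such that $r_J \geq 0$. Then $J \geq m(k)$, the difference $m(l) - J$ is bounded above by a constant, and
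$$
r_j \geq N(p^{J-j} - 1) \quad \mbox{for } j \leq J.
$$

Let $m(k) \leq j \leq J$. By lemma \ref{compare}, we have $I^l \subset p^{r_j} T_{j+2a}$. Hence $x$ defines a class $x_j \in H^n(T_j/p^{r_j})$ that comes from level $j + 2a$. By proposition \ref{uniform}, $p^{2c} x_j$ is the reduction of $\iota_j(h_j)$ for some $h_j \in \Lambda_j$. For $j < J$, the classes $x_j$ and $x_{j+1}$ have the same image in $H^n(T_j/p^{r_{j+1}})$. The same proposition then gives
$$
h_j - h_{j+1} \in p^{r_{j+1} - c_1} \Lambda_j \subset p^{r_{j+1} - c_1 - \nu(J-j)} \Lambda_J.
$$
The last exponent is at least $N(p^{t-1} - 1) - c_1 - \nu t$, where $t = J - j$. This is bounded below independently of $t$. Summing over $j$, and using the bound on $m(l) - J$, we find a constant $c'$ such that $h := p^{c'} h_{m(k)}$ lies in $\Lambda_{m(l)}$.

The class $\iota_{m(k)}(h)$ reduces to $p^{2c + c'} x_{m(k)}$. It remains to apply $\theta$ modulo $p^r$, which is a morphism of $B$-algebras.

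\subsection{Proposition} \label{kernel} \emph{If $X = X_0$, there is a constant $c_3$ such that, for all $k \geq 0$,
$$
p^{k + c_3} \Lambda \subset \ker \pi_k \subset p^{k - c_1} \Lambda.
$$}

{\bf Proof : } If $\pi_k(h) = 0$, then $\iota_0(h)$ reduces to $0$ in $H^n(T_0/p^k)$ by lemma \ref{compare}. The second inclusion thus follows from proposition \ref{uniform}.

Since $m(k)$ grows logarithmically, we can choose $c_3$ such that $k - 1 + c_3 \geq \nu\, m(k)$ for all $k \geq 0$. We prove the first inclusion by induction on $k$, the case $k = 0$ being trivial. Let $h \in p^{k - 1 + c_3} \Lambda$. Then $h \in \Lambda_{m(k)}$, and $\pi_k(h)$ maps to $\pi_{k-1}(h) = 0$. As $p \in I$, multiplication by $p$ on $B/I^k$ factors through $B/I^{k-1}$. Hence $\pi_k(ph) = 0$.

\subsection{Remark} \label{slopes} Let $H = \bigoplus H^\lambda$ be the slope decomposition, and choose a lattice $\Lambda^\lambda$ in each $H^\lambda$. There is a constant $c_4$ such that, for all $m \geq 0$,
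$$
p^{c_4} \Lambda_m \subset \bigoplus_\lambda p^{\lfloor m\lambda \rfloor} \Lambda^\lambda \subset p^{-c_4} \Lambda_m.
$$
Indeed, this assertion does not depend on the lattices and may be checked over an algebraic closure of $\kappa$. There, it is clear from the Dieudonn\'e-Manin classification (cf. \cite{Ka79}, section 1.4).

\subsection{Theorem} \label{main} \emph{Let $X$ be a proper scheme over $\kappa$, and let $\lambda_1 \leq \cdots \leq \lambda_b$ be the slopes of $H^n_{\rig}(X/K)$, counted with multiplicities. Let $M(l,k)$ be the image of $H^n_{\Inf}(X,l) \to H^n_{\Inf}(X,k)$. There exist constants $C$ and $C'$ such that, whenever $k \geq 1$ and $l \geq Ck^2$,
$$
\big|\, e_i(M(l,k)) - \max(0,\ k - \lambda_i \log_p l) \,\big| \leq C' \quad \mbox{for } i \leq b,
$$
and $\sum_{i > b} e_i(M(l,k)) \leq C'$.}

\bigskip

{\bf Proof : } Write $M = M(l,k)$ and $Q = \pi_k(\Lambda_{m(l)})$. Since $\pi_k$ is induced by $\pi_l$ on $\Lambda_{m(l)}$, we have $Q \subset M$. Since $p^k \in I^k$, proposition \ref{image} with $r = k$ gives $p^{c_2} M \subset Q$. Thus, for all $i$,
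$$
e_i(Q) \leq e_i(M) \leq e_i(Q) + c_2.
$$

Let $a_1 \leq \cdots \leq a_b$ be the exponents of the elementary divisors of $\Lambda_{m(l)}$ in $\Lambda$. By remark \ref{slopes}, $a_i = \lambda_i \log_p l + O(1)$. For any integer $u$, we have
$$
\Lambda_{m(l)}/(\Lambda_{m(l)} \cap p^u \Lambda) \simeq \bigoplus_{i=1}^b W/p^{\max(0,\, u - a_i)}.
$$
By proposition \ref{kernel}, $Q$ is a quotient of this module for $u = k + c_3$, and maps onto it for $u = k - c_1$. This proves the estimate for $i \leq b$, and shows that $e_i(M) \leq c_2$ for $i > b$.

Finally, $H^n_{\Inf}(X,l) \to H^n_{\Inf}(X,k)$ factors through $H^n(T_{m(k)+2a}/p^k) \to H^n(T_{m(k)}/p^k)$. By proposition \ref{uniform}, we have $e_i(M) = 0$ for $i > g$.

\subsection{Corollary} \label{limit} \emph{For any proper scheme $X$ over $\kappa$, we have
$$
\dim_K H^n_{\rig}(X/K) = \lim_{k \to \infty} \frac{\length M(k^3,k)}{k}
\quad \mbox{and} \quad
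\lambda_i = \lim_{k \to \infty} \frac{k - e_i(M(k^3,k))}{3 \log_p k}.
$$}

If $Z$ is a closed subscheme of $X$, our atlas induces an atlas of $Z$ with the same ring $B$ and an ideal $I_Z \supset I$. The infinitesimal cohomology of the pair is the cohomology $H^n_{\Inf}(X,Z,k)$ of the mapping fiber of $B/I^k \to B/I_Z^k$.

\subsection{Proposition} \emph{Let $V = X \setminus Z$, where $X$ is proper over $\kappa$. Then theorem \ref{main} and corollary \ref{limit} hold for the groups $H^n_{\Inf}(X,Z,k)$ and the slopes of $H^n_{\rig,c}(V/K)$.}

\bigskip

{\bf Proof : } Choose $N$ and $e$ that work for both $I$ and $I_Z$. The maps $\phi$ and $\theta$, and the inverse and homotopy of proposition \ref{frob}, commute with restriction from $X$ to $Z$. We may thus replace every complex by the corresponding mapping fiber. By the excision triangle of \cite{Be86}, the fiber for $E$ computes $H^\bullet_{\rig,c}(V/K)$, which is finite dimensional. The fiber for $B/I$ computes the cohomology of the ideal of $Z$, which is finite dimensional too. From lemma \ref{rational} on, the proofs apply without change.

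\bigskip

We turn to mixed characteristic, and assume that the generic fiber $X_K$ is smooth. By the filtered Poincar\'e lemma in characteristic $0$, we have $H^n_{\Inf}(X,l) \otimes K = H^n(X_K, \Omega^{<l})$. This is $H^n_{\dR}(X_K)$ as soon as $l \geq n+2$.

\subsection{Definition} For $l \geq n+2$, the \emph{$l$-th infinitesimal lattice} $L_l$ is the image of $H^n_{\Inf}(X,l)$ in $H^n_{\dR}(X_K)$. If $\eta$ is a non zero class, $\delta_l(\eta)$ is the smallest integer $\delta$ such that $p^\delta \eta \in L_l$.

\bigskip

The map $\pi_{n+2}$ extends to a linear map
$$
\spe : H^n_{\rig}(X_0/K) \longrightarrow H^n_{\dR}(X_K).
$$
After inverting $p$, the map $\theta$ is the restriction of functions from a tube to an infinitesimal neighborhood of the generic fiber. It extends to differential forms, and so $\spe$ is the usual specialization map. In particular, it is bijective when $X$ is smooth over $W$ (\cite{Be86}).

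\subsection{Theorem} \label{growth} \emph{Let $X$ be a proper $W$-scheme with smooth generic fiber, and let $\eta \in H^n_{\dR}(X_K)$ be a non zero class.
\begin{enumerate}
\item If $\eta$ is in the image of $\spe$, then
$$
\delta_l(\eta) = \lambda \log_p l + O(1),
$$
where $\lambda$ is the smallest slope such that $\eta \in \spe(\bigoplus_{\lambda' \leq \lambda} H^{\lambda'})$.
\item If $\eta$ is not in the image of $\spe$, then $\liminf \delta_l(\eta)/l > 0$.
\item If $X$ is smooth over $W$, the exponents of the elementary divisors of $L_l$ in $L_{n+2}$ are $\lambda_i \log_p l + O(1)$, where the $\lambda_i$ are the slopes of $H^n_{\rig}(X_0/K)$.
\end{enumerate}}

{\bf Proof : } Let $k = n+2$ and $L = L_k$. Let $p^t$ kill the $p$-power torsion of $B(n+1)/I(n+1)^k$. If $p^r y$ is a cocycle of degree $n$ in $B/I^k$, so is $p^t y$. Hence, for $r \geq t$, a class of $H^n_{\Inf}(X,k)$ that vanishes in $H^n(B/(I^k + p^r B))$ is divisible by $p^{r-t}$. We apply proposition \ref{image} with $r = \lfloor l/(Ck) \rfloor$ and obtain, for large $l$,
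$$
\spe(\Lambda_{m(l)}) \subset L_l \subset p^{-c_2}\big(\spe(\Lambda_{m(l)}) + p^{r-t} L\big).
$$

Projecting to the cokernel of $\spe$ gives the second assertion. For the first one, the left inclusion and remark \ref{slopes} give $\delta_l(\eta) \leq \lambda\, m(l) + O(1)$. In the quotient of $H^n_{\dR}(X_K)$ by $\spe(\bigoplus_{\lambda' < \lambda} H^{\lambda'})$, the class $\eta$ is non zero. By the right inclusion, the image of $L_l$ in this quotient lies in that of $p^u L$, with $u = \min(\lambda\, m(l), r) + O(1)$. Since $r$ grows linearly, we get the opposite inequality.

If $\spe$ is bijective, then $p^{r-t} L \subset \spe(\Lambda_{m(l)})$ for large $l$. The last assertion therefore follows from remark \ref{slopes}.

\subsection{Remarks} Formation of $B/I^l$ commutes with flat base change. If $X$ is proper and smooth over an open subset of ${\rm Spec}\, \Z$, we thus get a single sequence of lattices in $H^n_{\dR}(X_{\mathbf Q})$. It determines the Newton polygons at all the primes of the base.

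\bigskip

Our proof uses the finiteness of rigid cohomology and does not give a new proof of it. The constants are not effective, and we do not know whether the condition $l \geq Ck^2$ is optimal.

%
%
\section{The Hodge filtration of higher level on a smooth scheme}

In this section, $R$ is a ring in which $p^r = 0$, and $R_0 = R/pR$. Divided powers are compatible with those of $pR$. Let $X$ be a separated quasi-compact scheme which is smooth over $R$ or over $R_0$. We let $X_0 = X \otimes_R R_0$, and we denote by $X_0^{(m)}$ its pull-back by the $m$-th power of the Frobenius of $R_0$. We use an atlas in which $Y_i$ is a smooth lifting of $U_i$ to $R$.

\subsection{Notations} \label{coord} Let $P_m$ be the envelope of level $m$ of $I$ in $B$. As a $B$-algebra, it is the usual divided power envelope of the ideal generated by $p$ and the $f^{p^m}$ for $f \in I$ (\cite{Be96}, 1.4.1). The cohomology of $P_m$ is the crystalline cohomology of level $m$, written $H^n_{\cris,m}(X/R)$.

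\bigskip

Assume that the atlas has a single chart $Y = {\rm Spec}\, S$, with \'etale coordinates $t_1, \ldots, t_d$. For $J \in \mathbf N^d$, let $q_J! = \prod_i \lfloor J_i/p^m \rfloor!$ and $\tau^{\{J\}} = \tau^J/q_J!$. Let $\partial^{\langle J \rangle} = q_J!\, \partial^{[J]}$, where $\partial^{[J]}$ is the divided derivative. The $\tau^{\{J\}}$ form a basis of a graded Hopf algebra $\Gamma$ over $\Z_{(p)}$, in which the $\tau_i$ are primitive of weight $1$. Let $(\bigoplus_w C_w, \delta)$ be its cobar complex, graded by the weight. By \cite{Be96}, 1.5.3 (see also \cite{LQ04}, 2.5), we have $P_m(q) = S \otimes \Gamma^{\otimes q}$ and
$$
d(f \otimes x) = f \otimes \delta x + \sum_{J \neq 0} \partial^{\langle J \rangle}(f) \otimes \tau^{\{J\}} \otimes x.
$$
When $X$ is smooth over $R$, the $m$-PD filtration is $I^{\{k\}} = \bigoplus_{w \geq k} S \otimes C_w$. It is preserved by the maps $P_m \to P_j$ for $j \leq m$. The image of $H^n(I^{\{k\}})$ in $H^n_{\cris,m}(X/R)$ is the $k$-th step $\Fil^k$ of the \emph{Hodge filtration}.

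\bigskip

The next statement is Berthelot's Frobenius descent. We include a proof because we need its compatibility with change of level.

\subsection{Proposition} \label{frobcris} \emph{There are isomorphisms $H^n_{\cris}(X_0^{(m)}/R) \simeq H^n_{\cris,m}(X/R)$. For $j \leq m$, they identify the change of level map with the map $F^{m-j}$ induced by the relative Frobenius $X_0^{(j)} \to X_0^{(m)}$.}

\bigskip

{\bf Proof : } Choose smooth affine liftings $Y^{(j)}$ of $U_0^{(j)}$, with $Y^{(0)} = Y$, and liftings $Y^{(j)} \to Y^{(j+1)}$ of the relative Frobenius. The map $Y \to Y^{(m)}$ is finite, locally free and surjective, so the corresponding ring map has a linear retraction. Let $D_m$ be the complex of level $0$ of the atlas $Y^{(m)}$ of $X_0^{(m)}$. The ideal of this atlas generates in $B$ the same ideal as $p$ and the $f^{p^m}$ for $f \in I$. Since divided power envelopes commute with flat base change (\cite{BO}, 3.21), $P_m$ is the base change of $D_m$ to $B$. By proposition \ref{descent}, $D_m \to P_m$ is a homotopy equivalence. The composites $D_m \to P_m \to P_j$ and $D_m \to D_j \to P_j$ agree by the universal property of $D_m$.

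\subsection{Lemma} \label{vanish} \emph{In the local situation of \ref{coord}, let $a_0 \geq a_1 \geq \cdots \geq 0$ be integers. Then $G = \bigoplus_w p^{a_w} S \otimes C_w$ is a subcomplex of $P_m$. If $a_w \geq r$ for all $w \leq qp^m$, then $H^q(G) = 0$.}

\bigskip

{\bf Proof : } The first assertion is clear from the formula for $d$. The graded dual of $\Gamma \otimes \F_p$ is the tensor product of $d$ copies of the algebra
$$
\F_p[\xi_0, \ldots, \xi_m]/(\xi_0^p, \ldots, \xi_{m-1}^p),
$$
where $\xi_j$ is dual to $\tau^{\{p^j\}}$ and has weight $p^j$ (cf. \cite{Be96}, 2.2.5). For $j < m$, the minimal resolution of $\F_p$ over $\F_p[\xi_j]/(\xi_j^p)$ has differentials $\xi_j$ and $\xi_j^{p-1}$. Over $\F_p[\xi_m]$, it has the single differential $\xi_m$. All of these have weight at most $p^m$. By the K\"unneth formula, $H^q(C_w \otimes \F_p) = 0$ for $w > qp^m$. The terms of $C_w$ are finite free $\Z_{(p)}$-modules, so the universal coefficient formula gives $H^q(M \otimes C_w) = 0$ for any module $M$ and the same $w$.

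Let $S_u$ be the set of $f \in S$ killed by all $\partial^{\langle J \rangle}$ with $|J| > u$. We have $S_{-1} = 0$, and $S_u = S$ for large $u$ because $p$ is nilpotent. Moreover, $\partial^{\langle J \rangle} S_u \subset S_{u-1}$ for $J \neq 0$. Thus the $\bigoplus_w (S_u \cap p^{a_w} S) \otimes C_w$ form a finite filtration of $G$ by subcomplexes. Its quotients are direct sums of complexes $M \otimes C_w$ with $w > qp^m$, and the lemma follows.

\subsection{Theorem} \label{hodge} \emph{Let $X$ be smooth over $R$ and $0 \leq j \leq m$. In $H^n_{\cris,m}(X/R)$, we have
$$
\Fil^{np^j + 1} \subset \ker F^{m-j} \subset \Fil^{p^{j+1}}.
$$
In particular, $\Fil^k = \ker F^{m-j}$ whenever $np^j < k \leq p^{j+1}$.}

\bigskip

{\bf Proof : } In level $j$, the complex of sheaves defined by $I^{\{np^j + 1\}}$ is exact in degrees at most $n$, by lemma \ref{vanish} and remark \ref{local}. Hence $\Fil^{np^j+1} H^n_{\cris,j}(X/R) = 0$, which gives the first inclusion.

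Let $k = p^{j+1}$. For $|J| < k$, the integer $q_J!$ is prime to $p$ in every level $\geq j$. Therefore the maps
$$
B/I^k \to P_m/I^{\{k\}} \to P_j/I^{\{k\}}
$$
are bijective. A class that vanishes in $H^n(P_j)$ thus vanishes in $H^n(P_m/I^{\{k\}})$.

\subsection{Theorem} \label{exact} \emph{Let $n \leq p-2$. Assume either that $X$ is smooth over $R$, or that $X$ is smooth over $R_0$ and $r \leq p^m$. Then
$$
H^n((X/R)_{\Inf}, \mathcal O/\mathcal I^{p^{m+1}}) \simeq H^n_{\cris}(X_0^{(m)}/R),
$$
and the projection $\mathcal O/\mathcal I^{p^{m+2}} \to \mathcal O/\mathcal I^{p^{m+1}}$ induces the relative Frobenius.}

\bigskip

{\bf Proof : } Let $k = p^{m+1}$. We construct a cosimplicial ideal $\mathcal J_m \subset P_m$ such that $B/I^k \to P_m/\mathcal J_m$ is bijective, $H^q(\mathcal J_m) = 0$ for $q \leq p-1$, and $\mathcal J_{m+1}$ maps into $\mathcal J_m$. The theorem then follows from proposition \ref{frobcris}.

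If $X$ is smooth over $R$, the ideal $I^{\{k\}}$ has these properties, by lemma \ref{vanish} and the previous proof.

If $X$ is smooth over $R_0$, let $\mathcal J_m$ be generated by $I^k$ and the divided powers $\gamma_s(f^{p^m})$ for $f \in I$ and $s \geq p$. This ideal is functorial in the embedding. Any two smooth liftings are locally isomorphic, so by remark \ref{local} we may check the required properties in the situation of \ref{coord}. Along $U(q)$, the ideal $I(q)$ is then generated by $p$ and the variables $\tau_i$ of the $q$ factors $\Gamma$. The ideals
$$
G^u = \bigoplus_w p^{\max(0,\, u-w)} S \otimes C_w
$$
satisfy $G^u G^v \subset G^{u+v}$, and $I$ maps into $G^1$.

We claim that $\mathcal J_m = G^k$. Consider a generator $p^{\max(0,\, k - |J|)} \tau^{\{J\}}$ of $G^k$. If all $J_i < k$, it is a unit multiple of an element of $I^k$. Otherwise it is a multiple of some $\gamma_s(\tau_i^{p^m})$ with $s \geq p$. Conversely, let $f = pb_0 + \sum b_i \tau_i$ be in $I$. Since $p^{p^m} = 0$, the multinomial formula gives $f^{p^m} = \sum (b_i \tau_i)^{p^m} + ph$ with $h \in I^{p^m}$. For all $s$, both
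$$
\gamma_s((b_i \tau_i)^{p^m}) = b_i^{sp^m} \tau_i^{\{sp^m\}} \quad \mbox{and} \quad \gamma_s(ph) = \gamma_s(p) h^s
$$
lie in $G^{sp^m}$. By the addition formula, so does $\gamma_s(f^{p^m})$. This proves the claim.

Now $B/I^k$ and $P_m/G^k$ are both equal to $\bigoplus_{|J| < k} (S/p^{k - |J|}) \tau^J$. If $w \leq (p-1)p^m$, then $k - w \geq p^m \geq r$, so lemma \ref{vanish} gives the vanishing. Finally, change of level preserves the $G^u$.

%
%
\section{Closed invariant forms on an abelian scheme}

Let $A$ be an abelian scheme of relative dimension $g$ over a ring $R$ in which $p$ is nilpotent. We write $\mathbf D_m = H^1_{\cris}(A_0^{(m)}/R)$. This is the value on $R$ of the Dieudonn\'e crystal of $A_0^{(m)}$, and it is locally free of rank $2g$ (\cite{BBM}, section 2.5). Note that $\mathbf D_0 = H^1_{\dR}(A/R)$.

\bigskip

Le Stum and Quir\'os define the filtered module $\omega^{(m)}_{A,0}$ of closed invariant forms of level $m$. They identify it with the kernel $\Fil^1$ of the map $H^1_{\cris,m}(A/R) \to H^1(A, \mathcal O_A)$, endowed with its Hodge filtration (\cite{LQ04}, 3.9 and 4.13). This only uses their Poincar\'e lemma with constant coefficients, which is not affected by the gap concerning local freeness pointed out in \cite{Mi}.

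\subsection{Theorem} \label{abelian} \emph{The module $\omega^{(m)}_{A,0}$ is the kernel of the composite map
$$
\mathbf D_m \stackrel{F^m}{\longrightarrow} H^1_{\dR}(A/R) \longrightarrow H^1(A, \mathcal O_A).
$$
For $0 \leq j \leq m$ and $p^j < k \leq p^{j+1}$, we have
$$
\Fil^k \omega^{(m)}_{A,0} = \ker\,(F^{m-j} : \mathbf D_m \to \mathbf D_j).
$$}

{\bf Proof : } The map $P_m \to B/I$ factors through $P_0$, so the first assertion follows from proposition \ref{frobcris}. The second one is the case $n = 1$ of theorem \ref{hodge}.

\subsection{Corollary} \label{field} \emph{Let $A$ be an abelian variety over $\kappa$, with $a$-number $a(A)$ and $p$-rank $f(A)$. Then
$$
\dim \omega^{(1)}_{A,0} = g + a(A) \quad \mbox{and} \quad \dim \omega^{(m)}_{A,0} = 2g - f(A) \ \mbox{ for } m \geq g.
$$
For $m \geq 1$, the map $H^1_{\cris,m}(A/\kappa) \to H^1(A, \mathcal O_A)$ is surjective if and only if $A$ is ordinary.}

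\bigskip

{\bf Proof : } The map of theorem \ref{abelian} is the surjection $H^1_{\dR}(A^{(m)}) \to H^1(A^{(m)}, \mathcal O)$, followed by the $m$-th iterate of the Hasse-Witt map. This iterate has rank $g - a(A)$ for $m = 1$, and rank $f(A)$ for $m \geq g$. It has rank $g$ exactly when $A$ is ordinary.

\subsection{Corollary} \emph{Let $A$ be an abelian variety over $\kappa$, with slopes $\lambda_1 \geq \cdots \geq \lambda_{2g}$. For each $m \geq 1$, let $A_m$ be any abelian scheme over $W/p^m$ that lifts $A$. Then
$$
e_i\big(\Fil^2 \omega^{(m)}_{A_m,0}\big) = m\lambda_i + O(1).
$$
In particular, $A$ is supersingular if and only if $e_1(\Fil^2 \omega^{(m)}_{A_m,0}) - m/2$ is bounded.}

\bigskip

{\bf Proof : } By theorem \ref{abelian}, this module is the kernel of the reduction modulo $p^m$ of $F^m : H^1_{\cris}(A^{(m)}/W) \to H^1_{\cris}(A/W)$. Since $p^m$ kills the cokernel of $F^m$, this kernel has the same elementary divisors as $F^m$. We conclude with remark \ref{slopes}.

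\subsection{Remark} For an elliptic curve and $m \geq 1$, corollary \ref{field} gives dimension $1$ in the ordinary case and $2$ in the supersingular case. This extends to all $p$ and $m$ the computation for the Legendre family in \cite{LQ04}, 4.11. The corollary also shows that the short exact sequence announced in \cite{LQ04}, 4.14 requires an ordinarity hypothesis as soon as $m \geq 1$.

%
%
\end{document}
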